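\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{example}{Example}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\Prob{{\mathbb P}}
\def\one{{\mathbf 1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{Delocalization for the Triangle Equation\\ with Random Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the triangle operators of Dynnikov and Novikov with independent
random coefficients. For positive coefficients we locate the transition
between localization and delocalization at zero energy. It is governed by
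the growth rates of three random Pascal triangles. If one rate is negative,
the Cauchy kernel decays exponentially. If all three are positive, it cannot
decay faster than a power, and the associated Hamiltonian is not dynamically
localized. The same delocalization holds, at any strength of disorder, for
the random hopping and random flux models on the honeycomb and square
lattices. The power bound holds in every dimension.
\end{abstract}

\section*{Introduction}

How much of discrete complex analysis survives when the coefficients are made
random? Dynnikov and Novikov~\cite{dn} showed that the operator $1+t_1+t_2$
on the triangular lattice behaves like a complex derivative. It has
constants, polynomials, and a Cauchy formula whose kernel is the Pascal
triangle. They came to it from spectral theory. Schr\"odinger operators on
this lattice factorize through \emph{triangle operators}
$$Q=a_0(n)+a_1(n)t_1+a_2(n)t_2,$$
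and for special coefficients $Q^+Q$ resembles the Landau operator, although
no magnetic field is present. Later work \cite{nov,dy15,dy18} developed the
function theory for constant coefficients. One of the deepest properties of
the Landau operator is that disorder cannot localize all its states
\cite{bes,gks}. We prove that triangle operators share this property, and
for positive coefficients we determine the range in which they do.

The operator $H=\left(\begin{smallmatrix}0&Q^+\\Q&0\end{smallmatrix}\right)$
is the Hamiltonian of the honeycomb lattice with random hopping. The study of
such models goes back to Dyson~\cite{dyson}. Gade and Wegner \cite{gw,gade}
predicted that in two dimensions they escape Anderson localization at zero
energy. Motrunich, Damle and Huse~\cite{mdh} described a localized phase at
strong anisotropy and related the problem to random dimers and strings.
Rigorous results give localization near the edges of the spectrum
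\cite{kn,knnn}, and they describe chains and strips of fixed width
\cite{gs,sh}. We know of no earlier proof that localization fails for these
models in dimension two or higher.

Our results are as follows. None of them requires the disorder to be weak or
to have a density.

\begin{enumerate}
\item Let the law of the coefficients have the symmetry of the honeycomb,
square or cubic lattice. The coefficients may be complex. Then the Green
function at zero energy is of order one at distance $L$ with probability at
least $cL^{-d}$, where $d$ is the dimension (Theorem~\ref{sym}). For $d=2$,
dynamical localization fails in every neighborhood of zero energy
(Corollary~\ref{symdyn}).
\item Let the coefficients of a triangle operator be positive, and let
$f_0,f_1,f_2$ be the growth rates of its three Pascal kernels. If some $f_k$
is negative, the Green function at zero energy is that Pascal kernel and
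decays exponentially. If all $f_k$ are positive, both conclusions of~1 hold
(Theorems~\ref{phase} and~\ref{phasedyn}). So delocalization occupies an open
region of parameters, and its boundary is identified.
\end{enumerate}

For constant coefficients the conditions $f_k>0$ are the triangle
inequalities for $a_0,a_1,a_2$. They describe the liquid phase of Kenyon,
Okounkov and Sheffield~\cite{kos}.

The proofs use the winding vector of $Q$, known as a weak topological
invariant. For general ergodic coefficients it is a real vector and need not
be integral \cite{ps,ss}. We show that localization and independence together
force it to be integral. That non-integral values go with delocalization was
observed in the physics literature \cite{bmsa,fulga,ch}. The idea of
exploiting the circumference of a cylinder goes back to Lieb, Schultz and
Mattis~\cite{lsm}; Kozma and Sidoravicius~\cite{ks} used a parity argument of
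this kind in the Lorentz mirror model. The main obstacle here is that no
Wegner estimate is available at zero energy, where the density of states is
expected to diverge. We replace it by the positivity of a determinant.

We do not prove that there is continuous spectrum, and we leave open the
critical case $\min f_k=0$. Appendix~2 answers the question on higher
dimensions with which \cite{dn} ends.

\section{Random first order operators}

Let $S\subset\Z^d$ be finite, and let $t^s$ be the shift,
$(t^s\psi)_n=\psi_{n+s}$. We consider operators
\begin{equation}\label{Q}
Q=\sum_{s\in S}a_st^s,\qquad (Q\psi)_n=\sum_{s\in S}a_s(n)\psi_{n+s}.
\end{equation}
Throughout we assume that
\begin{enumerate}
\item[(i)] the complex vectors $a(n)=(a_s(n))_{s\in S}$, $n\in\Z^d$, are
independent, identically distributed and bounded;
\item[(ii)] $\E\log|a_s|>-\infty$ for at least one vertex $s$ of the convex
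hull $\conv S$.
\end{enumerate}
The adjoint is denoted by $Q^+$, and
$H=\left(\begin{smallmatrix}0&Q^+\\Q&0\end{smallmatrix}\right)$. We write
$|n|$ for the maximum norm and put $\rho=\max_{s\in S}|s|$. Positive
constants $c,C$ may depend on $S$ and on the law of $a(0)$.

\begin{defi}
An affine automorphism $\sigma$ of $\Z^d$ is a \emph{symmetry} if
$\sigma(S)=S$ and the vector $(a_{\sigma s}(0))_{s\in S}$ has the same law as
$a(0)$. The operator $Q$ is called \emph{balanced} if its symmetries have no
common fixed point in $\Z^d$.
\end{defi}

If $\sigma s=gs+v$ is a symmetry, then the matrix
\begin{equation}\label{relabel}
Q'(m,n)=Q(gm,\sigma n)
\end{equation}
has the form \eqref{Q} and the same law as $Q$.

\begin{example}
For $S=\{0,e_1,\dots,e_d\}$ we call $Q$ a \emph{simplex operator}; for $d=2$
it is a triangle operator. It is balanced if the $d+1$ coefficients are
independent and identically distributed, since the only common fixed point of
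the symmetries is then the center of the simplex.
\end{example}

\begin{example}
Take a nearest neighbor Hamiltonian on the cubic lattice of dimension $d$,
with zero diagonal. Let the amplitudes from odd to even sites be independent,
with the same law on parallel bonds. Numbering the even sites and the odd
sites by $\Z^d$ brings it to the form $H$. The set $S$ is centrally symmetric
about a point outside $\Z^d$, so $Q$ is balanced. Positive amplitudes give
the random hopping model. Uniform phases give the random flux model.
\end{example}

Bounded random operators that are covariant under translations form a von
Neumann algebra with the trace $\tau(X)=\E X(0,0)$. The Fuglede--Kadison
determinant is defined by $\log\Delta(X)=\frac12\tau\log(X^+X)$. The following
lemma is a standard approximation argument, cf.~\cite{luck}.

\begin{lemm}\label{det}
Let $F$ run through the sets of lattice points in growing dilates of a
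parallelepiped. Let $Q_F$ be the restriction of the matrix $Q$ to
$F\times F$, and let $Q'_F$ be a square matrix obtained from it by deleting
$o(|F|)$ prescribed rows and columns. Then
$$\log\Delta(Q)\geqslant\limsup|F|^{-1}\E\log|\det Q_F'|.$$
In particular, $\Delta(Q)>0$.
\end{lemm}

\begin{proof}
Let $0<\kappa\leqslant1$. Comparing singular values we get
$$|\det Q'_F|^2\leqslant\kappa^{-o(|F|)}\det(Q_F^+Q_F+\kappa).$$
We have $|F|^{-1}\E\tr p(Q_F^+Q_F)\to\tau p(Q^+Q)$ for polynomials $p$, and
hence for $p(x)=\log(x+\kappa)$. Letting $\kappa\to0$ gives the inequality.
For the vertex $s$ in (ii), a submatrix with rows $F'$ and columns $F'+s$ is
triangular in a suitable order, with $a_s(n)$ on the diagonal. So
$\log\Delta(Q)\geqslant\E\log|a_s|$.
\end{proof}

The operators $Q^+Q$ and $QQ^+$ have the same spectral distribution with
respect to $\tau$. By Lemma~\ref{det} it has no atom at zero. Thus, almost
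surely, $Q$ and $Q^+$ are injective on $\ell^2(\Z^d)$, and the operator $U$
in the polar decomposition $Q=U(Q^+Q)^{1/2}$ is unitary. Moreover, the
increasing function $N(\eta)=\tau\bigl(\eta^2(Q^+Q+\eta^2)^{-1}\bigr)$
satisfies
\begin{equation}\label{dos}
\int_0^1N(\eta)\,\frac{d\eta}\eta=
\frac12\,\tau\log\bigl(1+(Q^+Q)^{-1}\bigr)<\infty.
\end{equation}

The regularized \emph{Cauchy kernel} is $G_\eta=Q^+(QQ^++\eta^2)^{-1}$. It is
an off-diagonal block of the Green function $(H-i\eta)^{-1}$. Its decay is
controlled by the following local property of solutions.

\begin{defi}
A site $x$ is an \emph{$L$-peak} if there is a function $\psi$ with
$\psi_x=1$ and $|\psi|\leqslant1$ that satisfies one of the equations
$Q\psi=0$, $Q^+\psi=0$ at all sites $n$ with $|n-x|\leqslant L$. We denote
the probability of this event by $q_L$.
\end{defi}

The event depends only on the coefficients within distance $L+\rho$ of $x$.

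\begin{lemm}\label{green}
Let $L\geqslant\rho$ and $\Gamma_L=\{n:L-\rho<|n|\leqslant L+\rho\}$. With
probability at least $q_L$ we have
$$\liminf_{\eta\to0}\sum_{n\in\Gamma_L}
\bigl(|G_\eta(0,n)|+|G_\eta(n,0)|\bigr)\geqslant c.$$
Hence
$\liminf_{\eta\to0}\sum_{n\in\Gamma_L}\E|G_\eta(0,n)|^\alpha\geqslant c\,q_L$
for $0<\alpha\leqslant1$.
\end{lemm}

\begin{proof}
Let $0$ be an $L$-peak for the equation $Q\psi=0$, and let $\varphi$ be the
restriction of $\psi$ to $|n|\leqslant L$. Then $Q\varphi$ is bounded and
supported in $\Gamma_L$. Since $Q$ is injective, $G_\eta Q\varphi\to\varphi$
in $\ell^2$. Evaluate this at the origin. For the other equation use
$G_\eta^+Q^+\varphi\to\varphi$. The last assertion follows from Fatou's lemma
and translation invariance.
\end{proof}

Thus a power lower bound for $q_L$ rules out the fractional moment condition
of Aizenman and Molchanov~\cite{am} at zero energy. We also consider the
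usual dynamical notion of localization, see~\cite{aw}.

\begin{defi}\label{dl}
The operator $H$ is \emph{dynamically localized near zero} if there are an
interval $I=(-E_0,E_0)$ and constants $C,\mu>0$ such that, for all sites
$x,y$ of the two copies of $\Z^d$,
$$\E\sup_{t\in\R}\bigl|\bigl(e^{itH}\one_I(H)\bigr)(x,y)\bigr|
\leqslant Ce^{-\mu|x-y|}.$$
\end{defi}

\section{Winding vectors and peaks}

Suppose for a moment that the coefficients are $M\Z^d$-periodic. For
$k\in\R^d$, let $Q(k)$ be the operator $\sum_sa_se^{ik\cdot s}t^s$ acting on
functions on the torus $(\Z/M)^d$. Each term of its determinant comes from a
permutation of the torus, whose $M^d$ steps belong to $S$ and add up to an
element of $M\Z^d$. So $\det Q(k)$ is a trigonometric polynomial with
frequencies in $M\Z^d\cap M^d\conv S$. If it has no real zeros, then
$$\arg\det Q(k)=M^d\,\theta\cdot k+\text{a continuous periodic function}.$$
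We call $\theta$ the \emph{winding vector}. The argument principle, applied
along rational directions, gives
\begin{equation}\label{lattice}
\theta\in M^{1-d}\Z^d\cap\conv S.
\end{equation}
If $M$ is replaced by a multiple, the determinant is replaced by a product of
its translates, and $\theta$ does not change.

\begin{lemm}\label{junction}
Let $a,a'$ be two $M\Z^d$-periodic fields of coefficients, and let
$1\leqslant j\leqslant d$. Let $a''$ be equal to $a$ for $n_j<0$ and to $a'$
for $n_j\geqslant0$. If none of the three fields has an $L$-peak, then the
winding vectors of $a$ and $a'$ are defined and $\theta_j=\theta'_j$.
\end{lemm}

\begin{proof}
A real zero of $\det Q(k)$ gives a solution whose modulus is periodic. At a
maximum of the modulus there is a peak. So $\theta$ and $\theta'$ are defined.

Let the operator $Q''$ with coefficients $a''$ act on $\ell^2$ of the
cylinder $\Z\times(\Z/M)^{d-1}$, whose axis is the $j$th direction. Up to an
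operator of finite rank, it is the direct sum of two block Toeplitz operators
on opposite half-lines. Their symbols are invertible, and the determinants of
the symbols have winding numbers $M^{d-1}\theta_j$ and $M^{d-1}\theta_j'$. By
the Gohberg--Krein index theorem~\cite{gk}, $Q''$ is Fredholm of index
$\pm M^{d-1}(\theta_j-\theta_j')$. If the index is not zero, then $Q''$ or its
adjoint has a nonzero solution in $\ell^2$ of the cylinder. The lift of this
solution to $\Z^d$ attains its maximum modulus, which gives a peak.
\end{proof}

We return to random coefficients. Let $a^M$ be the field obtained by taking
independent vectors on $\{0,\dots,M-1\}^d$ and extending them periodically.

\begin{prop}\label{integer}
There are constants $c_0,C_0>0$, depending only on $S$, with the following
property. If $L\geqslant1$ and $q_L\leqslant c_0L^{-d}$, then there are an
\emph{integer} vector $\theta\in\conv S$ and a period $M\in[2L,C_0L]$ such
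that the winding vector of $a^M$ is defined and equal to $\theta$ with
probability at least $9/10$.
\end{prop}

\begin{proof}
Put $M_0=2(L+\rho)+1$. Let $M,M'\in[M_0,6M_0]$, where $M'/M$ is $1$, $2$ or
$3$. Take independent fields $a^M$ and $a^{M'}$ and join them as in
Lemma~\ref{junction}. In each of the three fields, the coefficients in any
cube with $M_0$ sites on a side are independent and have the original law. So
each site is an $L$-peak with probability $q_L$. By periodicity, only
$O(L^d)$ sites have to be examined. Therefore, if $c_0$ is small,
\begin{equation}\label{agree}
\Prob\bigl(\theta_j(a^M),\ \theta_j(a^{M'})\text{ are defined and equal}\bigr)
\geqslant1-\delta,\qquad\delta=\frac1{10d}.
\end{equation}

Take first $M'=M$. Two independent copies of $\theta_j(a^M)$ agree with
probability at least $1-\delta$. Hence this variable takes some value
$\theta_j^M$ with probability at least $1-\delta$. Now \eqref{agree} shows that
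the non-random vectors $\theta^M$ and $\theta^{M'}$ coincide for $M'=2M$ and
for $M'=3M$.

Start from the power of two in $[M_0,2M_0)$. As long as the current period is
even, halve it if it is at least $2M_0$, and triple it otherwise. The period
stays in $[M_0,6M_0)$ and ends at a power of three. The vector $\theta^M$ is
the same all along. By \eqref{lattice}, the denominators of its coordinates
divide both a power of two and a power of three. So it is integral.
\end{proof}

\begin{theo}\label{sym}
If $Q$ is balanced, then $q_L>c_0L^{-d}$ for all $L\geqslant1$.
\end{theo}

\begin{proof}
Otherwise take $\theta$ and $M$ from Proposition~\ref{integer}. Let
$\sigma s=gs+v$ be a symmetry. For the operator \eqref{relabel} we have
$\det Q(k)=\pm e^{iM^dk\cdot v}\det Q'(g^Tk)$, so the winding vector of $Q$ is
the image under $\sigma$ of that of $Q'$. Each of them equals $\theta$ with
probability at least $9/10$. Hence $\sigma\theta=\theta$ for all symmetries,
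which is impossible for an integer vector.
\end{proof}

\begin{rem}
The constant $c_0$ does not depend on the strength of the disorder. For
$d=1$ and $S=\{0,1\}$ the function $\log|\psi_n|$ is a two-sided random walk,
and the order $L^{-1}$ is exact.
\end{rem}

\section{Random Pascal triangles}\label{pascal}

In this section $Q$ is a simplex operator with \emph{positive} coefficients,
$c\leqslant a_k(n)\leqslant C$. Let $s_0,\dots,s_d$ be the points of $S$ and
$a_0,\dots,a_d$ the corresponding coefficients. For each $k$ we have
\begin{equation}\label{Ak}
Q=a_k(1+A_k)t^{s_k},\qquad A_k=\sum_{j\ne k}\frac{a_j}{a_k}\,t^{s_j-s_k}.
\end{equation}
The matrix
\begin{equation}\label{pas}
P_k=t^{-s_k}\sum_{l\geqslant0}(-A_k)^l\,a_k^{-1}
\end{equation}
is a fundamental solution: $QP_k=1$. Each of its entries receives a
contribution from at most one value of $l$. For $d=2$ and unit coefficients
it is the Pascal triangle used in the Cauchy formula of~\cite{dn}. In general,
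$A_k^l(x,y)$ is the sum over directed paths of length $l$ from $x$ to $y$ of
the products of their weights, that is, the partition function of a directed
polymer.

The sequence $\max_y\E\log A_k^l(0,y)$ is superadditive in $l$. So the
\emph{growth rate}
$$f_k=\lim_{l\to\infty}\frac1l\max_y\E\log A_k^l(0,y)$$
exists. The $l$ steps of a directed path use $l$ independent layers of
coefficients, and changing one layer changes $\log A_k^l(x,y)$ by a bounded
amount. We apply Azuma's inequality to each of the $O(l^{d-1})$ nonzero
entries of a row. For every $\varepsilon>0$ this gives
\begin{equation}\label{azuma}
\Prob\Bigl(\Bigl|\frac1l\log\sum_yA_k^l(0,y)-f_k\Bigr|>\varepsilon\Bigr)
\leqslant C_\varepsilon e^{-c_\varepsilon l}.
\end{equation}
The same holds for the column sums $\sum_yA_k^l(y,0)$.

\begin{theo}\label{phase}
a) If $f_k<0$ for some $k$, then $q_L\leqslant Ce^{-cL}$. Almost surely
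$G_\eta\to P_k$ entrywise as $\eta\to0$, and
$\E|P_k(0,n)|^\alpha\leqslant Ce^{-c|n|}$ for some $\alpha>0$.

b) If $f_k>0$ for all $k$, then $q_L>c_0L^{-d}$ for all large $L$.
\end{theo}

\begin{proof}
a) By \eqref{Ak}, a solution of $Q\psi=0$ in the cube $|n|\leqslant L$
satisfies $\psi_0=\bigl((-A_k)^lt^{s_k}\psi\bigr)_{-s_k}$ with $l=L-2$. So a
peak for this equation forces a row sum of $A_k^l$ to be at least $1$. A peak
for $Q^+$ forces a column sum to be at least $c$. Both events are
exponentially unlikely by \eqref{azuma}. The moment bound follows from
\eqref{azuma} and the inequality $A_k^l(x,y)\leqslant C^l$. Almost surely each
column $g=P_k\delta_n$ belongs to $\ell^2$, and then
$G_\eta\delta_n=G_\eta Qg\to g$.

b) Suppose that $q_L\leqslant c_0L^{-d}$, and take $\theta$ and $M$ from
Proposition~\ref{integer}. The only integer points of the simplex are its
vertices, so $\theta=s_k$ for some $k$. Consider the field $a^M$, and regard
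$A_k$ as a matrix on the torus $(\Z/M)^d$. Restrict the determinant that
defines $\theta$ to the line of quasimomenta having equal scalar products
with all the vectors $s_j-s_k$, $j\ne k$. We see that, with probability at
least $9/10$, the polynomial $\det(1+zA_k)$ has no zeros on the unit circle
and has winding number zero along it. Then it has no zeros in the unit disc,
and the spectral radius of $A_k$ is less than $1$.

On the other hand, since $M\geqslant2L$, each row sum of $A_k^L$ on the torus
has the same law as on $\Z^d$. By \eqref{azuma}, all these sums exceed $1$
with probability at least $1-CM^de^{-cL}$. A non-negative matrix with such
row sums has spectral radius greater than $1$. For large $L$ this is a
contradiction.
\end{proof}

\begin{example}
Let $d\geqslant2$, and let the $d+1$ coefficients be independent and
identically distributed. The inequality between the arithmetic and geometric
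means gives $f_k\geqslant\log d>0$. Now multiply $a_0$ by $\lambda\geqslant1$.
The rates $f_k$ with $k\ne0$ do not decrease, and $f_0$ becomes
$f_0-\log\lambda$. So case b) holds for $1\leqslant\lambda<e^{f_0}$ and case
a) holds for $\lambda>e^{f_0}$.
\end{example}

\section{Dynamical localization and integrality}

Theorems~\ref{sym} and~\ref{phase} do not by themselves exclude dynamical
localization, since peaks might come from well localized eigenfunctions with
extremely small energies. We now deal with this possibility for $d=2$. The
coefficients are again arbitrary, subject to (i) and (ii). Put
$$Y_\eta=(Q^+Q+\eta^2)^{1/2},\qquad V_\eta=QY_\eta^{-1},$$
and let ${\cal F}_{n,L}$ be the $\sigma$-algebra generated by the coefficients
within distance $L$ of $n$. The spectral theorem gives
\begin{equation}\label{UV}
\sum_n\E|U(0,n)-V_\eta(0,n)|^2\leqslant N(\eta).
\end{equation}

\begin{lemm}\label{decay}
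If $H$ is dynamically localized near zero, then there is $\mu>0$ such that,
for $0<\eta\leqslant1/2$,
\begin{gather*}
\E|V_\eta(0,n)|\leqslant C\log(1/\eta)\,e^{-\mu|n|},\qquad
\E|Y_\eta^{-1}(0,n)|\leqslant C\eta^{-1}e^{-\mu|n|},\\
\E|U(0,n)|\leqslant Ce^{-\mu|n|},\qquad
\E\bigl|V_\eta(m,n)-\E\bigl(V_\eta(m,n)\mid{\cal F}_{n,L}\bigr)\bigr|
\leqslant C\eta^{-1}e^{-\mu L}.
\end{gather*}
\end{lemm}

The proof is given in Appendix~1. Under the same assumption we can define the
winding vector of $Q$ in infinite volume by
\begin{equation}\label{theta}
\theta=\sum_nn\,\E|U(0,n)|^2.
\end{equation}

\begin{theo}\label{quant}
If $d=2$ and $H$ is dynamically localized near zero, then $\theta\in\Z^2$.
\end{theo}

\begin{proof}
We prove that $\theta_2\in\Z$; the other coordinate is treated in the same
way. We shall replace $U$ by an operator that depends locally on the
coefficients, wrap it on a cylinder, and show that its flow along the
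cylinder is almost an integer and almost non-random. For the flow of a unitary
operator and its integrality see \cite{kitaev,ass}.

\smallskip\noindent{\it A local approximation.}
For a large integer $L$ put $\eta=e^{-\mu L/2}$, $V=V_\eta$ and
$r=\lceil C_1\log L\rceil$, where $C_1$ is a large constant. By \eqref{dos},
the series $\sum_LN(e^{-\mu L/2})$ converges, while $\sum_L1/(L\log L)$
diverges. So there is a sequence of values of $L$ along which
\begin{equation}\label{sparse}
L\,r\,N(\eta)\to0.
\end{equation}
All limits below are taken along this sequence. Define
$$W(m,n)=\E\bigl(V(m,n)\mid{\cal F}_{n,L}\bigr)\quad\text{for }|m-n|\leqslant r,$$
and $W(m,n)=0$ otherwise. The entries of $V$ and $W$ are at most $1$ in
modulus. By Lemma~\ref{decay},
\begin{equation}\label{WV}
\sum_n\E|W(0,n)-V(0,n)|\leqslant L^{-10}.
\end{equation}
Put
$$D=1-V^+V,\quad D'=1-VV^+,\qquad
\widetilde D=1-W^+W,\quad\widetilde D'=1-WW^+.$$
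Then $D\geqslant0$, $D'=UDU^+$ and $\tau(D)=\tau(D')=N(\eta)$. By \eqref{WV},
each entry of $\widetilde D-D$ and of $\widetilde D'-D'$ has expected modulus
at most $2L^{-10}$. So on any set of $O(L^2)$ sites these differences have
expected trace norm $o(1)$.

The entries of $W$ are functions of finitely many coefficients, and we may
apply these functions to other fields. Let $M=10L$ or $M=10L+1$. Take
independent coefficients on the cylinder $(\Z/M)\times\Z$, and let $W$ be the
resulting operator on the cylinder. On any rectangle of width at most $3L$,
the entries of $W,\widetilde D,\widetilde D'$ have the same joint law as in
the plane. For an integer $h$, let $\Theta_h$ be the indicator of
$\{n_2\geqslant h\}$. Define the flow through the level $h$ by
$$\Phi_h=\sum_{m,n}|W(m,n)|^2\bigl(\Theta_h(m)-\Theta_h(n)\bigr),$$
where $m,n$ run over the cylinder. Then
\begin{equation}\label{mean}
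\E\Phi_h=-M\theta^{(L)},\qquad\text{where}\quad
\theta^{(L)}=\sum_{n\in\Z^2}n_2\,\E|W(0,n)|^2.
\end{equation}
The number $\theta^{(L)}$ is computed in the plane and does not depend on $M$.
By \eqref{UV}, \eqref{WV} and the decay of $U$, we have
$|\theta^{(L)}-\theta_2|\leqslant CrN(\eta)^{1/2}+o(1)\to0$.

\smallskip\noindent{\it The flow is almost non-random.}
We have
$$\Phi_0-\Phi_{3L}=\sum_{0\leqslant n_2<3L}
\bigl(\widetilde D(n,n)-\widetilde D'(n,n)\bigr).$$
Cut this part of the cylinder into a bounded number of rectangles $R$ of
width at most $2L$. The contribution of $R$ can be estimated in the plane. Up
to an error of expected size $o(1)$, it equals
$$\tr(\one_RD)-\tr(\one_RD')=\tr(DT),\qquad T=\one_R-U^+\one_RU.$$
The operator $T$ is self-adjoint, of finite rank, and $\|T\|\leqslant1$. Let
$Z$ be the set of sites within distance $r$ of the boundary of $R$. Since
$T=U^+(U\one_R-\one_RU)$, the trace norm of $T(1-\one_Z)$ is at most the sum of
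$|U(m,n)|$ over the pairs with $|m-n|\geqslant r$ that have one site in $R$.
The expectation of this sum is $o(1)$ if $C_1$ is large. So we may replace
$T$ by $\one_ZT\one_Z$. Since $D\geqslant0$,
$$\E\bigl|\tr(D\,\one_ZT\one_Z)\bigr|\leqslant\E\tr(\one_ZD)
\leqslant CLrN(\eta)\to0.$$
Thus $\E|\Phi_0-\Phi_{3L}|\to0$. But $\Phi_0$ and $\Phi_{3L}$ depend on
disjoint sets of coefficients, so they are independent and identically
distributed. Jensen's inequality gives
\begin{equation}\label{nonrandom}
\E|\Phi_0-\E\Phi_0|\to0.
\end{equation}

\smallskip\noindent{\it The flow is almost an integer.}
Now let $Z$ be the ring $|n_2|\leqslant5r$ on the cylinder, and put
$$\varepsilon=\|\one_Z\widetilde D\one_Z\|_1+\|\one_Z\widetilde D'\one_Z\|_1,$$
where $\|\cdot\|_1$ is the trace norm. Cut the ring into a bounded number of
pieces of width about $L$. The two operators have range $2r$, so they couple
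only equal or adjacent pieces. Each block can therefore be estimated in the
plane, where $D$ and $D'$ are non-negative and the trace norm of their
restriction to a set is its trace. This gives
$\E\varepsilon\leqslant CLrN(\eta)+o(1)\to0$.

Write $\Theta=\Theta_0$ and put
$$J=\Theta W-W\Theta,\qquad\Pi=\Theta+W^+J.$$
The operator $J$ is supported within distance $r$ of the level $0$. Hence
$\ell^2(Z)$ is invariant under $\Pi$, and the trace of $\Pi$ on this space is
$\Phi_0$ plus an integer. From $\Theta J+J\Theta=J$ and
$JW^+=\Theta WW^+-W\Theta W^+$ we get
$$\Pi^2-\Pi=\widetilde D\,\Theta W^+J-W^+\Theta\widetilde D'J.$$
In this formula $\widetilde D$ and $\widetilde D'$ can be replaced by their
restrictions to $Z$. If $\varepsilon\leqslant1$, then $W\one_Z$ and
$W^+\one_Z$ have norm at most $\sqrt2$, and so
$\|\Pi^2-\Pi\|_1\leqslant C\varepsilon$. By Weyl's inequality, the eigenvalues
$\lambda$ of $\Pi$ on $\ell^2(Z)$ satisfy
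$\sum|\lambda^2-\lambda|\leqslant C\varepsilon$. Since
$\dist(\lambda,\{0,1\})\leqslant2|\lambda^2-\lambda|$, we conclude that
\begin{equation}\label{almost}
\E\dist(\Phi_0,\Z)\to0.
\end{equation}

\smallskip
By \eqref{mean}, \eqref{nonrandom} and \eqref{almost}, we have
$\dist(M\theta^{(L)},\Z)\to0$ for both $M=10L$ and $M=10L+1$. Subtracting, we
get $\dist(\theta^{(L)},\Z)\to0$. Hence $\theta_2\in\Z$.
\end{proof}

\begin{coro}\label{symdyn}
If $d=2$ and $Q$ is balanced, then $H$ is not dynamically localized near
zero. In particular, this holds for the random hopping and random flux models
on the honeycomb and square lattices, with independent identically
distributed amplitudes satisfying {\rm(i)} and {\rm(ii)}.
\end{coro}

\begin{proof}
Suppose that it is. By \eqref{relabel}, the probability distribution
$n\mapsto\E|U(0,n)|^2$ is invariant under all symmetries. So its mean $\theta$
is a common fixed point of the symmetries. By Theorem~\ref{quant} it is
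integral, a contradiction.
\end{proof}

\begin{rem}
Assumption (ii) cannot be dropped. If the amplitudes vanish with probability
close to one, then $H$ splits into finite blocks and is dynamically localized.
\end{rem}

\section{Delocalization for positive triangle operators}

It remains to connect the vector \eqref{theta} with the growth rates $f_k$.
For a covariant operator $X$ and $\beta\in\R^d$ put
$$X^\beta(m,n)=e^{\beta\cdot(n-m)}X(m,n),\qquad
(\partial X)(m,n)=(n-m)X(m,n).$$
The function $\log\Delta(Q^\beta)$ is the random counterpart of the Ronkin
function used in~\cite{kos}. We need two known facts about $\Delta$.
\begin{itemize}
\item It is defined and multiplicative on the algebra of affiliated operators
$X$ with $\tau\log^+|X|<\infty$, which contains all the spaces $L^p(\tau)$
\cite{hs}.
\item For a bounded covariant operator $A$ there is a compactly supported
probability measure $\nu$ on $\mathbb C$, the Brown measure, such that
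$\log\Delta(1+zA)=\int\log|1+z\lambda|\,d\nu(\lambda)$ for all
$z\in\mathbb C$ \cite{brown}.
\end{itemize}

\begin{lemm}\label{tilt}
If $H$ is dynamically localized near zero, then for all small $\beta$
$$\log\Delta(Q^\beta)\geqslant\log\Delta(Q)+\theta\cdot\beta.$$
\end{lemm}

\begin{proof}
Let $X$ be bounded, with $\E|X(0,n)|\leqslant Ce^{-\mu|n|}$. Its $n$th diagonal
has norm $O(e^{-\mu|n|/p})$ in $L^p(\tau)$. So $X^\beta$ is a smooth function
of $\beta$ with values in $L^8(\tau)$, in a neighborhood of zero that depends
only on $\mu$. For two such operators,
$(X_1X_2)^\beta=X_1^\beta X_2^\beta$, and the trace of this product does not
depend on $\beta$.

Suppose that $X^{-1}$ is also of this kind. Then
$X^{\beta+h}=X^\beta(1+B)$, where $B=(X^{-1})^\beta(X^{\beta+h}-X^\beta)$
satisfies
$$\tau(B)=h\cdot\tau(X^{-1}\partial X)+O(|h|^2),\qquad\tau(B^+B)=O(|h|^2).$$
The inequality $\log x\leqslant x-1$ gives
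$\log\Delta(1+B)\leqslant\re\tau(B)+\frac12\tau(B^+B)$. We use this for steps
$h$ in both directions along a segment and let their size tend to zero. The
result is
\begin{equation}\label{affine}
\log\Delta(X^\beta)=\log\Delta(X)+\beta\cdot\re\tau(X^{-1}\partial X).
\end{equation}

By Lemma~\ref{decay}, formula \eqref{affine} applies to $U$ and to
$Y_\eta=Q^+V_\eta+\eta^2Y_\eta^{-1}$, in a neighborhood that does not depend on
$\eta$. For $U$ the slope is $\theta$. For $Y_\eta$ it is zero, because
$Y_\eta$ is self-adjoint and $\partial Y_\eta$ is skew-adjoint. Therefore
$$\log\Delta(U^\beta Y_\eta^\beta)=\theta\cdot\beta+\log\Delta(Y_\eta)
\geqslant\theta\cdot\beta+\log\Delta(Q).$$
Put $Y_0=U^+Q$. Since $\|Y_\eta-Y_0\|\leqslant\eta$, Lemma~\ref{decay} gives
$$\E|(Y_\eta-Y_0)(0,n)|\leqslant
C\min\bigl(\eta,\ \log(1/\eta)e^{-\mu|n|}\bigr).$$
Hence, for small $\beta$, we have $Y_\eta^\beta\to Y_0^\beta$ in $L^4(\tau)$
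and $U^\beta Y_\eta^\beta\to Q^\beta$ in $L^2(\tau)$ as $\eta\to0$. Finally,
$\log\Delta(X)=\inf_{\kappa>0}\frac12\tau\log(X^+X+\kappa)$ is upper
semicontinuous on $L^2(\tau)$, which gives the assertion.
\end{proof}

From now on $Q$ is a triangle operator with positive coefficients, as in
Section~\ref{pascal}. Planarity enters through the next lemma.

\begin{lemm}\label{paths}
If $f_k>0$, then $\log\Delta(1+A_k)>0$.
\end{lemm}

\begin{proof}
Choose coordinates in which the steps of $A=A_k$ are $(1,0)$ and $(0,1)$. Fix
$l$ and $y$ with $\gamma=\E\log A^l(0,y)>0$. For large $K$ let
$$F=\{n:\ 0\leqslant n_1+n_2\leqslant Kl,\ |n_1-n_2|\leqslant4K(l+1)\},$$
and let $x_i=i(l+1)(1,-1)$ for $0\leqslant i<K$. The matrix $(1+A)_F$ is
triangular with determinant $1$. Consider the minor of its inverse with rows
$x_i$ and columns $x_i+Ky$. By the Lindstr\"om--Gessel--Viennot
lemma~\cite{gv}, its modulus is the total weight of families of $K$ disjoint
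directed paths in $F$ joining $x_i$ to $x_i+Ky$. There are no cancellations,
since disjoint paths in the plane keep their order.

If the $i$th path passes through all the points $x_i+jy$, then the paths are
automatically disjoint. So the modulus of the minor is at least
$$\prod_{0\leqslant i,j<K}A^l\bigl(x_i+jy,\ x_i+(j+1)y\bigr),$$
and its expected logarithm is at least $\gamma K^2$. By Jacobi's identity, the
minor equals, up to sign, a minor of $(1+A)_F$ with $K$ rows and columns
deleted. Since $|F|$ is of order $K^2$, Lemma~\ref{det} applied to $1+A$
completes the proof.
\end{proof}

\begin{theo}\label{phasedyn}
Let $Q$ be a triangle operator with $c\leqslant a_k(n)\leqslant C$. If
$f_0,f_1,f_2$ are all positive, then $H$ is not dynamically localized near
zero.
\end{theo}

\begin{proof}
Suppose that it is. By Theorem~\ref{quant}, the barycentric coordinates
$b_0,b_1,b_2$ of $\theta$ with respect to the triangle $S$ are integers.

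Conjugation by a character of $\Z^2$ preserves the trace $\tau$ and can
multiply $A_k$ by any phase. So $\Delta(1+zA_k)$ depends only on $|z|$.
Averaging Brown's formula over the argument of $z$ we get
$$\phi_k(u):=\log\Delta(1+e^uA_k)=\int\log^+|e^u\lambda|\,d\nu_k(\lambda).$$
The function $\phi_k$ is convex, its slopes lie in $[0,1]$, and it tends to
zero as $u\to-\infty$. Choose $\beta$ so that $\beta\cdot(s_j-s_k)=u$ for both
$j\ne k$. Then
$$Q^\beta=e^{\beta\cdot s_k}a_k(1+e^uA_k)t^{s_k},\qquad
\theta\cdot\beta=\beta\cdot s_k+(1-b_k)u.$$
Lemma~\ref{tilt} now reads
$$\phi_k(u)\geqslant\phi_k(0)+(1-b_k)u\qquad\text{for small }|u|.$$
Hence $0\leqslant b_k\leqslant1$ for each $k$. These integers add up to one, so
$b_k=1$ for some $k$. For this $k$ the convex function $\phi_k$ has a minimum
at $u=0$, and therefore $\phi_k(0)=0$. This contradicts Lemma~\ref{paths}.
\end{proof}

\section*{Appendix~1}

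\begin{proof}[Proof of Lemma~\ref{decay}]
The constant $\mu$ will be decreased several times. Put
${\cal R}_\lambda=(H-i\lambda)^{-1}$. We first show that
\begin{equation}\label{res}
\E|{\cal R}_\lambda(x,y)|\leqslant C\lambda^{-1}e^{-\mu|x-y|},
\qquad0<\lambda\leqslant1.
\end{equation}
For the part
${\cal R}_\lambda\one_I(H)=i\int_0^\infty e^{-\lambda t}e^{-itH}\one_I(H)\,dt$
this is immediate from Definition~\ref{dl}. For the other part, take a
non-random number $K\geqslant\|H\|^2+1$ and write
$${\cal R}_\lambda\bigl(1-\one_I(H)\bigr)=\frac{H+i\lambda}K\sum_{j\geqslant0}
\Bigl(1-\frac{H^2+\lambda^2}K\Bigr)^j\bigl(1-\one_I(H)\bigr).$$
The $j$th term has norm at most $C(1-E_0^2/K)^j$, which takes care of the terms
with $j\geqslant c|x-y|$. In the remaining terms the polynomial in $H$ has
bounded norm and range at most $|x-y|/2$, if $c$ is small and $|x-y|$ is
large. The entries of $\one_I(H)$ decay exponentially in the mean, by
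Definition~\ref{dl} with $t=0$. This proves \eqref{res}.

For $\lambda\geqslant1$, the Neumann series for $(H^2+\lambda^2)^{-1}$
converges at a uniform geometric rate. So its entries are bounded by
$C\lambda^{-2}e^{-\mu|x-y|}$.

Now use the formulas
\begin{gather*}
(H^2+\eta^2)^{-1/2}=\frac2\pi\int_0^\infty(H^2+\lambda^2)^{-1}\,du,
\qquad\lambda=\sqrt{\eta^2+u^2},\\
(H^2+\lambda^2)^{-1}=\frac{{\cal R}_\lambda-{\cal R}_\lambda^+}{2i\lambda},\qquad
H(H^2+\lambda^2)^{-1}=\frac{{\cal R}_\lambda+{\cal R}_\lambda^+}2.
\end{gather*}
The operators $Y_\eta^{-1}$ and $V_\eta$ are blocks of $(H^2+\eta^2)^{-1/2}$ and
$H(H^2+\eta^2)^{-1/2}$. Integration in $u$ gives the first two estimates of the
lemma.

By \eqref{dos} we have $N(\eta)\leqslant C/\log(1/\eta)$. Together with
\eqref{UV} this gives
$$\E|U(0,n)|\leqslant C\log(1/\eta)\,e^{-\mu|n|}+C\bigl(\log(1/\eta)\bigr)^{-1/2}.$$
The choice $\log(1/\eta)=e^{\mu|n|/2}$ proves the third estimate.

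For the last one, resample independently all the coefficients at distance more
than $L$ from $n$, and mark the new operators by a hat. For
$\lambda\leqslant1$, the resolvent identity and \eqref{res} give
$$\E\bigl\|({\cal R}_\lambda-\widehat{\cal R}_\lambda)\delta_n\bigr\|
\leqslant\frac C\lambda\sum_{|x-n|\geqslant L-\rho}\E|{\cal R}_\lambda(x,n)|
\leqslant C\lambda^{-2}e^{-\mu L},$$
and the same holds for the adjoints. For $\lambda\geqslant1$, the first $cL$
terms of the two Neumann series agree on $\delta_n$. So
$H(H^2+\lambda^2)^{-1}\delta_n$ changes by at most $C\lambda^{-2}e^{-\mu L}$.
Integrating in $u$ we obtain
$\E|V_\eta(m,n)-\widehat V_\eta(m,n)|\leqslant C\eta^{-1}e^{-\mu L}$. Averaging
over the resampled coefficients completes the proof.
\end{proof}

\section*{Appendix~2}

The black simplices of our simplex operators meet only at vertices. A different
generalization to higher dimensions is proposed in \cite[Appendix~2]{dn}. There
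the $k$-simplices of a triangulated $k$-manifold are colored black and white,
so that simplices sharing a $(k-1)$-face have different colors. The question is
raised whether the maximum principle holds for the black simplex equation. It
does, because for $k\geqslant3$ this equation is rigid.

\begin{prop}
Let $k\geqslant3$, and let $\psi$ be a real function on the vertices whose sum
over each black $k$-simplex is zero. Then its sum is also zero over each white
$k$-simplex that has a vertex in the interior of the manifold. Thus, away from
the boundary, $\psi$ is a covariant constant in the sense of~\cite{dn}.
\end{prop}

\begin{proof}
Let $P$ be an interior vertex, and let $\alpha$ be a face of dimension less
than $k$ containing $P$. Each $(k-1)$-face containing $\alpha$ lies in one black
and one white simplex. Each $k$-simplex containing $\alpha$ has exactly
$k-\dim\alpha$ such faces. So $\alpha$ lies in equally many black and white
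simplices. This applies to every face spanned by $P$ and at most two other
vertices, since $k\geqslant3$. Expanding the squares we get
$$\sum_{\text{white }\sigma\ni P}\Bigl(\sum_{P'\in\sigma}\psi_{P'}\Bigr)^2=
\sum_{\text{black }\sigma\ni P}\Bigl(\sum_{P'\in\sigma}\psi_{P'}\Bigr)^2=0.
\qedhere$$
\end{proof}

\end{document}
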